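\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\Eucl}{g_{\mathrm{Eucl}}}
\newcommand{\hyp}{g_{\mathrm{hyp}}}
\newcommand{\PSL}{\mathrm{PSL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Harmonic maps into spheres without strong convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cocompact lattice acting on an irreducible symmetric space $X$ of noncompact type. Let $\rho_j$ be unitary representations of $\Gamma$ whose normalized traces converge to the regular trace. We construct equivariant harmonic maps from $X$ to round spheres whose energy densities converge smoothly to the bottom of the spectrum of $X$. No spectral gap and no random matrix theory are used. This theorem and a variant with cusps have the following consequences.
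\begin{itemize}
\item Every regular cover of a fixed compact hyperbolic triangle orbifold, if its systole is large, admits a conformal minimal immersion into a unit sphere with curvature uniformly close to $-8$.
\item The modular curves $X(\ell)$ admit conformal branched minimal immersions into unit spheres whose curvature converges to $-8$ in the mean.
\item Every closed quotient of $X$, in any rank, has finite covers with almost homothetic immersions into spheres which are harmonic for an arbitrarily small perturbation of the metric.
\end{itemize}
\end{abstract}

\section*{Introduction}

A minimal surface in a round sphere cannot have constant negative curvature \cite{Bry85}. A. Song discovered that it can come very close \cite{Son24}. He took a strongly convergent sequence of unitary representations of a surface group and minimized the energy among equivariant maps into spheres. He proved that the pullback metrics converge to a hyperbolic metric of curvature $-8$. M. Ancona, F. Labourie, A. Roig-Sanchis and J. Toulisse then used this method to find closed negatively curved minimal surfaces in spheres \cite{ALRT25}, as asked for by S.-T. Yau.

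Strong convergence is a demanding hypothesis. The examples used in \cite{Son24} rest on deep results about random matrices, and one cannot say which Riemann surfaces they produce. For congruence covers, the hypothesis contains an asymptotic form of Selberg's eigenvalue conjecture. For cocompact lattices in simple Lie groups of higher rank, we know of no example at all. Song asks whether almost hyperbolic minimal surfaces can be constructed explicitly.

We show that the limit geometry can already be reached from convergence of traces. In particular, it can be reached along \emph{every} sequence of normal covers with injectivity radius tending to infinity. The harmonic maps which exhibit it need not be minimizers.

\subsection{Convergence in distribution}
Throughout, $(X,g_X)$ is an irreducible symmetric space of noncompact type, of dimension $n\ge2$. We write $\Delta=-\operatorname{div}\nabla$, and $\lambda_0>0$ is the bottom of the spectrum of $\Delta$ on $L^2(X)$. For $(\mathbb H^2,\hyp)$ we have $\lambda_0=\frac14$. Lattices $\Gamma\subset\Isom(X)$ may have torsion.

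A sequence of unitary representations $\rho_j:\Gamma\to U(N_j)$ \emph{converges in distribution} if
$$\lim_{j\to\infty}\frac{1}{N_j}\tr\rho_j(\gamma)=0\qquad\text{for all }\gamma\in\Gamma\setminus\{e\}.$$
Call a sequence of finite index normal subgroups $\Gamma_j\subset\Gamma$ \emph{residual} if each $\gamma\neq e$ lies in only finitely many $\Gamma_j$. The regular representations of the groups $\Gamma/\Gamma_j$ then converge in distribution. Every lattice has a residual sequence, by Malcev's theorem.

Energy minimizers need not have the expected shape under this hypothesis. Adding a trivial summand to each $\rho_j$ preserves convergence in distribution, and makes the minimizers constant.

\subsection{Applications}
\textbf{Surfaces with many automorphisms.}
A closed hyperbolic surface is \emph{quasiplatonic of type $(p,q,r)$} if it is the quotient of $\mathbb H^2$ by a torsion-free normal subgroup of the $(p,q,r)$ triangle group in $\PSL_2(\mathbb R)$. Those of type $(2,3,7)$ are the Hurwitz curves. For each prime $\ell\equiv\pm1 \pmod 7$, A. Macbeath found three Hurwitz curves with automorphism group $\PSL_2(\mathbb F_\ell)$ \cite{Mac69}.

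\begin{thm}\label{app1}
Fix a hyperbolic type $(p,q,r)$ and $\epsilon>0$. Every quasiplatonic surface $\Sigma$ of this type with sufficiently large systole admits a conformal minimal immersion $\psi$ into a Euclidean unit sphere such that
$$\|\psi^*\Eucl-\tfrac18\hyp\|_{C^2(\Sigma)}<\epsilon\qquad\text{and}\qquad\max_\Sigma|K_{\psi^*\Eucl}+8|<\epsilon.$$
For a Macbeath curve with $\ell$ large, and for \emph{every} nontrivial irreducible representation $\rho$ of $\PSL_2(\mathbb F_\ell)$, there is such an immersion which is equivariant for a multiple of $\rho$.
\end{thm}

\textbf{Modular curves.}
Let $X(\ell)$ be the compact modular curve of level $\ell$, where $\ell$ is now any large integer. The next statement is a deterministic counterpart of Song's theorem on almost hyperbolic minimal surfaces.

\begin{thm}\label{app2}
There are conformal branched minimal immersions $\psi_\ell$ of $X(\ell)$ into Euclidean unit spheres, equivariant under $\PSL_2(\mathbb Z)$, such that the metrics $h_\ell:=\psi_\ell^*\Eucl$ satisfy
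$$\lim_{\ell\to\infty}\frac1{\Area(X(\ell),h_\ell)}\int_{X(\ell)}|K_{h_\ell}+8|\,dv_{h_\ell}=0.$$
Moreover, $(X(\ell),h_\ell)$ Benjamini--Schramm converges to $(\mathbb H^2,\frac18\hyp)$.
\end{thm}

\textbf{Locally symmetric spaces of any rank.}
Song also proved that closed hyperbolic surfaces have finite covers with almost homothetic harmonic immersions into spheres. If the metric may be perturbed slightly, this holds in all dimensions and ranks.

\begin{thm}\label{app3}
Let $(M,g_X)$ be a closed manifold covered by $X$, and let $M_j\to M$ be finite normal covers whose injectivity radii tend to infinity. There are smooth metrics $g_j\to g_X$ on $M$ and, for large $j$, harmonic immersions $\psi_j$ of $(M_j,g_j)$ into Euclidean unit spheres such that $\psi_j^*\Eucl$ descends to $M$ and converges to $\frac{\lambda_0}{n}g_X$. Both convergences are in the $C^\infty$-topology.
\end{thm}

\subsection{Main result}
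\begin{thm}[Main theorem]\label{main}
Let $\Gamma\subset\Isom(X)$ be a cocompact lattice, and suppose that $\rho_j:\Gamma\to U(N_j)$ converges in distribution. In each statement below, $j$ is large and $\psi_j$ is a smooth map from $X$ to the unit sphere of $(\mathbb C^{N_j})^{m_j}$, for some $m_j$, which is equivariant for $\rho_j^{\oplus m_j}$.
\begin{enumerate}
\item There are such maps which are harmonic for $g_X$ and satisfy $|d\psi_j|^2\to\lambda_0$ in $C^\infty$.
\item There are $\Gamma$-invariant smooth metrics $g_j\to g_X$, and such maps which are harmonic for $g_j$ and satisfy $\psi_j^*\Eucl\to\frac{\lambda_0}{n}g_X$. Both convergences are in $C^\infty$.
\item If $X=\mathbb H^2$ and $\Gamma$ is a triangle group, the maps in (1) are conformal minimal immersions, and $\psi_j^*\Eucl\to\frac18\hyp$ in $C^\infty$.
\end{enumerate}
\end{thm}

Theorem \ref{cusped} is a version of (3) for triangle groups with cusps.

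\subsection{Related work and comments}
The closest results are \cite{Son24} and \cite{ALRT25}, which both use strong convergence. We take from them the idea of making a harmonic map conformal by working over a base with trivial Teichm\"uller space. R. Caniato has since constructed negatively curved minimal surfaces in $\mathbb S^4$ by a different method \cite{Can26}. New strongly convergent representations, with a discussion of minimal submanifolds of higher dimension, appear in \cite{GKMP26}. On the other hand, $\mathrm{SL}_4(\mathbb Z)$ has no strongly convergent sequence of finite dimensional representations \cite{MdlS24}. The passage from strong convergence to spectral gaps of hyperbolic surfaces is due to W. Hide and M. Magee \cite{HM23}.

That extremal eigenvalues produce harmonic maps into spheres goes back to N. Nadirashvili \cite{Nad96}. See \cite{Pet18,KNPP} for higher eigenvalues, \cite{KKMS24} for problems with symmetry, and \cite{KS24,Vin26} for higher dimensions, where maximizers may be singular. Optimizing over potentials with a pointwise bound, and then removing the bound, is the device of \cite{GNS16,KNPP}. Proposition \ref{exist} is an equivariant version of their construction. Lemma \ref{test} is a form of the test map computation in \cite{BCG91,Son24}, and the eigenvalue counts are limit multiplicity arguments as in \cite{DW78}. What we add is the choice of an eigenvalue whose index is sublinear but lies above all exceptional eigenvalues, and the identification of the limit of its maximizers.

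The theorems fall short of what one would like in several ways. In dimension $n\ge3$ the maps are harmonic and almost homothetic, but we do not prove that they can be made exactly minimal. Unlike \cite{Son24}, we use a multiple of $\rho_j$, and outside case (3) we control the full pullback metric only after perturbing $g_X$. We do not prove embeddedness. Finally, the Riemann surfaces and representations in Theorem \ref{app1} are explicit, while the maps come from a variational problem.

\subsection{Outline of proof for the main theorem}
\emph{Step 1 (Skipping the exceptional eigenvalues).} The operator $\Delta+V$ twisted by $\rho_j$ has $o(N_j)$ eigenvalues which lie a definite amount below its spectrum on $X$. It has a positive proportion of $N_j$ eigenvalues near the bottom of that spectrum. So for a suitable $k_j=o(N_j)$, its $k_j$-th eigenvalue converges to the bottom of the spectrum on $X$, uniformly for $|V|\le1$.

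\emph{Step 2 (Maximizing).} We maximize this eigenvalue, suitably normalized, over invariant potentials with $|V|\le1$. By homogeneity of $X$, the only maximizer of the limit problem is $V=0$. Hence the maximizers $V_j$ converge weakly to $0$.

\emph{Step 3 (Removing the constraint).} The first order condition gives a vector valued eigenfunction $u_j$. Its norm is constant, except where $V_j=\pm1$. Weak convergence of $V_j$ forces $|u_j|$ and $|du_j|$ to converge uniformly to constants. The maximum principle then shows that $|u_j|$ is exactly constant for large $j$, so $u_j$ is a harmonic map into a sphere.

\emph{Step 4 (The pullback metric).} For (2), the metric is a further variable in the maximization. For (3), the Hopf differential vanishes.

\subsection{Organization of the paper}
Section \ref{sec1} studies twisted eigenvalues. Section \ref{sec2} proves the main theorem. Section \ref{sec3} treats cusps, and Section \ref{sec4} derives the applications.

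\section{Twisted eigenvalues and their limit}\label{sec1}

\subsection{An inequality on the symmetric space}
Let $\Gamma\subset\Isom(X)$ be a lattice. Choose a continuous $\chi\ge0$ on $X$ with $\sum_{\gamma}\chi\circ\gamma=1$, the sum being locally finite. For a $\Gamma$-invariant measure $\sigma$ and function $f$, set $\int_{\Gamma\backslash X}f\,d\sigma:=\int_X\chi f\,d\sigma$. We write $\fint$ for the mean over $\Gamma\backslash X$ with respect to the volume form $dv$ of $g_X$.

Let $a$ be a bounded, smooth, $\Gamma$-invariant field of trace-free symmetric endomorphisms of $TX$. The metric
$$g_a:=g_X(e^a\,\cdot\,,\cdot)$$
has volume form $dv$, and $|df|^2_{g_a}=\langle e^{-a}df,df\rangle$.

\begin{lem}\label{test}
Let $\sigma$ be a $\Gamma$-invariant signed Radon measure on $X$ with finite total variation on $\Gamma\backslash X$. Suppose that $\int_Xf^2d\sigma\le\int_X|df|_{g_a}^2dv$ for all real $f\in C^\infty_c(X)$. Then every $\Gamma$-invariant, bounded, smooth, Lipschitz function $\varphi$ satisfies
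$$\int_{\Gamma\backslash X}\varphi^2d\sigma\le\int_{\Gamma\backslash X}\Big(|d\varphi|^2_{g_a}+\frac{\lambda_0}{n}\tr(e^{-a})\,\varphi^2\Big)dv.$$
\end{lem}

\begin{proof}
Fix $o\in X$ with stabilizer $K\subset\Isom(X)$. Take $f\in C_c^\infty(X)$ of $L^2$-norm $1$ with $\int|df|^2\le\lambda_0+\epsilon$. The function $\kappa(x):=(\int_Kf(kx)^2dk)^{1/2}$ is $K$-invariant, Lipschitz and compactly supported. It has $L^2$-norm $1$, and $\lambda:=\int|d\kappa|^2\le\lambda_0+\epsilon$ by Cauchy--Schwarz. Extend it to an $\Isom(X)$-invariant function $\kappa(x,y)$ with $\kappa(x,o)=\kappa(x)$.

Any two points of $X$ are exchanged by an isometry. So the invariant functions $\kappa^2$ and $|d_x\kappa|^2$ are symmetric in $(x,y)$. Therefore
$$\int_X\kappa^2\,dv(y)=1,\qquad\int_X\kappa\,d_x\kappa\,dv(y)=0,\qquad\int_Xd_x\kappa\otimes d_x\kappa\,dv(y)=\frac\lambda ng_X.$$
The second identity is the derivative of the first. In the third, the left side is an invariant tensor of trace $\lambda$, and $X$ is irreducible.

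By approximation, the hypothesis applies to $x\mapsto\varphi(x)\kappa(x,y)$. Integrate the resulting inequality against $\chi(y)dv(y)$. All integrands and measures are invariant under the diagonal action of $\Gamma$, so the factor $\chi(y)$ may be replaced by $\chi(x)$. Now integrate first in $y$, use the three identities, and let $\epsilon\to0$.
\end{proof}

\subsection{Convergence of eigenvalues}
From here until the end of Section \ref{sec2}, $\Gamma$ is cocompact and $\rho_j$ converges in distribution. Note that $N_j\to\infty$. Indeed, the images of any finite set of elements of $\Gamma$ are asymptotically orthonormal for the normalized Hilbert--Schmidt product.

Let $V$ be a bounded, measurable, $\Gamma$-invariant real function. The operator $\Delta_{g_a}+V$ acts on $\rho_j$-equivariant maps $f:X\to\mathbb C^{N_j}$. We use the norm $\|f\|^2=\fint|f|^2$, so its quadratic form is
$$Q_{a,V}(f)=\fint\big(|df|^2_{g_a}+V|f|^2\big).$$
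Its spectrum is discrete. Let $\mu_{j,k}(a,V)$, $k\ge1$, be the eigenvalues in increasing order, with multiplicity. Let $\mu_\infty(a,V)$ be the bottom of the spectrum of the same operator on $L^2(X)$.

We let $a$ vary in a Hilbert space $\mathfrak h$. For part (1) of the main theorem, take $\mathfrak h=\{0\}$. For part (2), let $(a^{(i)})$ be an orthonormal basis of eigensections of $\nabla^*\nabla$ on invariant trace-free symmetric endomorphisms, with eigenvalues $\nu_i$. Let $\mathfrak h$ be the space on which
$$\Big\|\sum c_ia^{(i)}\Big\|_{\mathfrak h}^2:=C\sum e^{\nu_i}c_i^2$$
is finite. It is dense in the space of smooth fields $a$, and its closed unit ball is compact in $C^\infty$. We choose $C$ so large that the pointwise operator norm of $a$ is at most $\|a\|_{\mathfrak h}$. Set
$$\mathcal K:=\{(a,V);\ \|a\|_{\mathfrak h}\le1,\ |V|\le1\}.$$
With the $C^\infty$-topology for $a$ and the weak-$*$ topology for $V$, this is a compact, metrizable, convex set.

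\begin{prop}\label{eig}
There are positive integers $k_j=o(N_j)$ such that the functions $\mu_j:=\mu_{j,k_j}$ are continuous on $\mathcal K$, and
$$\mu_j(a_j,V_j)\to\mu_\infty(a,V)\qquad\text{whenever }(a_j,V_j)\to(a,V)\text{ in }\mathcal K.$$
The same holds along subsequences.
\end{prop}

\begin{proof}
\textbf{Equicontinuity.} Let $(a',V')\to(a,V)$ in $\mathcal K$. Write $V'-V=c+\Delta w$, with $c$ constant and $w$ invariant of mean zero. The Green operator is compact from $L^\infty$ to $C^1$, so $c\to0$ and $\|dw\|_\infty\to0$. Integration by parts gives
$$\Big|\fint(V'-V)|f|^2\Big|\le|c|\,\|f\|^2+2\|dw\|_\infty\|f\|\,\|df\|.$$
Hence $|Q_{a',V'}(f)-Q_{a,V}(f)|\le\eta\,(Q_{a,V}(f)+2\|f\|^2)$, where $\eta\to0$ does not depend on $j$ or $f$. The same estimate holds on $L^2(X)$. By the min-max principle, each of the numbers $\mu_{j,k}+2$ and $\mu_\infty+2$ changes by a factor in $[1-\eta,1+\eta]$.

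It therefore suffices to find $k_j$ such that $\mu_{j,k_j}\to\mu_\infty$ at each point of a countable dense subset of $\mathcal K$. We choose this subset so that all its potentials are smooth.

\textbf{Counting.} Fix $(a,V)$ in this subset, and let $p_t(x,y)>0$ be the heat kernel of $\Delta_{g_a}+V$ on $X$. If $D$ is a Dirichlet domain for $\Gamma$, then
\begin{equation}\label{heat}
\frac1{N_j}\sum_ke^{-t\mu_{j,k}}=\sum_{\gamma\in\Gamma}\frac{\tr\rho_j(\gamma)}{N_j}\int_Dp_t(x,\gamma x)\,dv(x)\ \longrightarrow\ \int_Dp_t(x,x)\,dv(x).
\end{equation}
The convergence is dominated, since $\sum_\gamma\int_Dp_t(x,\gamma x)\,dv$ is the finite heat trace for the trivial representation.

The limit equals $\int e^{-ts}d\nu(s)$. Here $\nu(B):=\tr(1_D\,P(B)\,1_D)$, and $P$ is the spectral resolution on $L^2(X)$. Since $P(B)$ commutes with $\Gamma$, we have $\nu(B)=0$ only if $P(B)=0$. So the support of $\nu$ is the spectrum. By the continuity theorem for Laplace transforms, $\frac1{N_j}\sum_k\delta_{\mu_{j,k}}$ converges vaguely to $\nu$. Thus for each integer $m\ge1$,
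\begin{equation}\label{count}
\#\{k;\ \mu_{j,k}\le\mu_\infty-\tfrac1m\}=o(N_j),\qquad\liminf_{j\to\infty}\frac{\#\{k;\ \mu_{j,k}\le\mu_\infty+\frac1m\}}{N_j}>0.
\end{equation}

As $(a,V)$ and $m$ vary, the first formula gives countably many sequences which are $o(N_j)$. By a diagonal argument, some sequence $k_j=o(N_j)$ eventually exceeds each of them. By \eqref{count}, $\mu_{j,k_j}\to\mu_\infty$ on the dense subset.
\end{proof}

\section{From convergence in distribution to harmonic maps}\label{sec2}

\subsection{The maximization problem}
Write $\overline V:=\fint V$, and define on $\mathcal K$
$$F_j(a,V):=\mu_j(a,V)-\overline V-\overline V^2-(\lambda_0+1)\|a\|^2_{\mathfrak h}.$$
This function is upper semicontinuous, so it has a maximizer $(a_j,V_j)$.

\begin{lem}\label{maxlim}
We have $\|a_j\|_{\mathfrak h}\to0$, $V_j\to0$ weak-$*$, and $\mu_j(a_j,V_j)\to\lambda_0$.
\end{lem}

\begin{proof}
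Consider a subsequence along which $(a_j,V_j)\to(a,V)$ and $\|a_j\|_{\mathfrak h}\to\alpha$. Then $\|a\|_{\mathfrak h}\le\alpha$. Since $F_j(a_j,V_j)\ge F_j(0,0)$, Proposition \ref{eig} gives
\begin{equation}\label{lower}
\lambda_0\le\mu_\infty(a,V)-\overline V-\overline V^2-(\lambda_0+1)\alpha^2.
\end{equation}
Apply Lemma \ref{test} to $\sigma=(\mu_\infty(a,V)-V)\,dv$ and $\varphi=1$. We have $\tr a=0$, and $e^{-s}\le1-s+s^2$ for $|s|\le1$. So
$$\mu_\infty(a,V)-\overline V\le\lambda_0(1+\alpha^2).$$
Comparing with \eqref{lower}, we find $\alpha=0$, $\overline V=0$ and $\mu_\infty(0,V)=\lambda_0$.

Lemma \ref{test} now says that $\fint(|d\varphi|^2+V\varphi^2)\ge0$ for all smooth invariant $\varphi$, with equality at $\varphi=1$. The first variation at $\varphi=1$ gives $V=0$. All subsequential limits are thus the same, and the last claim follows from Proposition \ref{eig}.
\end{proof}

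\subsection{The first order condition}
From now on $j$ is so large that $\|a_j\|_{\mathfrak h}<1$. Put
$$g_j:=g_{a_j},\qquad\Lambda_j:=\mu_j(a_j,V_j)\to\lambda_0,\qquad c_j:=1+2\overline{V_j}\to1.$$

\begin{lem}\label{EL}
For some $m_j$ there is a $\rho_j^{\oplus m_j}$-equivariant map $u_j:X\to(\mathbb C^{N_j})^{m_j}$ with $\fint|u_j|^2=1$ and
\begin{equation}\label{pde}
\Delta_{g_j}u_j=(\Lambda_j-V_j)u_j,
\end{equation}
such that
\begin{equation}\label{bang}
V_j=1\ \text{ a.e. on }\{|u_j|^2>c_j\},\qquad V_j=-1\ \text{ a.e. on }\{|u_j|^2<c_j\},
\end{equation}
and such that for all $b\in\mathfrak h$,
\begin{equation}\label{stress}
\frac{d}{ds}\Big|_{s=0}\fint\langle e^{-a_j-sb}du_j,du_j\rangle=2(\lambda_0+1)\langle a_j,b\rangle_{\mathfrak h}.
\end{equation}
\end{lem}

\begin{proof}
Let $E$ be the eigenspace of $\Lambda_j$. Given $(a,V)\in\mathcal K$, move along the segment from $(a_j,V_j)$ to $(a,V)$, parametrized by $s\in[0,1]$. Let $\dot Q$ be the derivative at $s=0$ of the quadratic form, restricted to $E$.

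The forms depend analytically on $s$ and have a fixed domain. So the eigenvalues issuing from $\Lambda_j$ are differentiable, and their derivatives at $0$ are the eigenvalues of $\dot Q$ \cite[Chapter VII, \S4]{Kat}. For small $s$, the $k_j$-th eigenvalue is one of them. By maximality, the least eigenvalue of $\dot Q$ is at most
$$R:=c_j\fint(V-V_j)+2(\lambda_0+1)\langle a_j,a-a_j\rangle_{\mathfrak h}.$$
In other words, $\tr(A\dot Q)-R\le0$ for some nonnegative Hermitian operator $A$ on $E$ of trace $1$.

The left side is affine in $A$ and in $(a,V)$, and $A$ ranges over a finite dimensional compact convex set. By the minimax theorem, a single $A$ works for all $(a,V)\in\mathcal K$. Write $A=\sum_{i=1}^{m_j}f_i\otimes f_i^*$ with $f_i\in E$, and set $u_j:=(f_1,\dots,f_{m_j})$.

Taking $a=a_j$ gives $\fint(V-V_j)(|u_j|^2-c_j)\le0$ whenever $|V|\le1$, which is \eqref{bang}. Taking $V=V_j$ and $a=a_j\pm sb$ with $s$ small gives \eqref{stress}.
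\end{proof}

\subsection{The norm is constant}
We will use interior elliptic estimates for vector valued maps. In H\"older norms their constants do not depend on the dimension of the target. To see this, apply the scalar estimate to $\operatorname{Re}\langle u,\xi\rangle$ and take the supremum over unit vectors $\xi$.

\begin{prop}\label{const}
For large $j$ we have $|u_j|^2\equiv c_j$. Moreover, $|du_j|^2_{g_j}\to\lambda_0$ uniformly.
\end{prop}

\begin{proof}
The potential in \eqref{pde} is uniformly bounded, and $g_j\to g_X$ smoothly. So $u_j$ lies in $W^{2,p}_{\mathrm{loc}}$ for all finite $p$, and is bounded in $C^{1,1/2}$ independently of $j$. Hence the invariant functions
$$\theta_j:=|u_j|^2,\qquad e_j:=|du_j|^2_{g_j}$$
form precompact families in $C^0(\Gamma\backslash X)$. They satisfy
\begin{equation}\label{theta}
\tfrac12\Delta_{g_j}\theta_j=(\Lambda_j-V_j)\theta_j-e_j.
\end{equation}

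By \eqref{bang}, $\fint|\theta_j-c_j|=\fint V_j(\theta_j-c_j)$. The right side tends to $0$, because $V_j\to0$ weak-$*$ and the functions $\theta_j-c_j$ are precompact. So $\theta_j\to1$ uniformly. Passing to the limit in \eqref{theta}, we get $e_j\to\lambda_0$ in the sense of distributions. By precompactness, this convergence is uniform too.

It follows that $\frac12\Delta_{g_j}\theta_j=-V_j+o(1)$ in $L^\infty$. So for large $j$, by \eqref{bang},
$$(\theta_j-c_j)\,\Delta_{g_j}\theta_j\le-|\theta_j-c_j|\qquad\text{a.e.}$$
The mean of the left side is $\fint|d\theta_j|^2_{g_j}\ge0$. Hence $\theta_j\equiv c_j$.
\end{proof}

\subsection{Convergence of the pullback metric}
\begin{proof}[Proof of Theorem \ref{main}]
The map $\psi_j:=u_j/\sqrt{c_j}$ takes values in the unit sphere. By \eqref{theta} and Proposition \ref{const}, $\Lambda_j-V_j=|d\psi_j|^2_{g_j}$. So \eqref{pde} is the harmonic map equation
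$$\Delta_{g_j}\psi_j=|d\psi_j|^2_{g_j}\psi_j.$$
Starting from the $C^{1,1/2}$ bound, Schauder estimates show that $\psi_j$ is smooth and is bounded in every $C^r$, independently of $j$. Thus the invariant tensors $\psi_j^*\Eucl$ are precompact in $C^\infty$, and any limit $h$ has trace $\lambda_0$. With $\mathfrak h=\{0\}$, this proves (1).

For (2), fix $b\in\mathfrak h$ and let $j\to\infty$ in \eqref{stress}. Since $\|a_j\|_{\mathfrak h}\to0$, we get $\fint\langle h,b\rangle=0$. By density of $\mathfrak h$, the trace-free part of $h$ vanishes. So $h=\frac{\lambda_0}ng_X$.

For (3), the Hopf differential $(\psi_j^*\Eucl)^{2,0}$ is holomorphic and $\Gamma$-invariant. It descends to a meromorphic quadratic differential on the Riemann sphere with at most three poles, all simple. A nonzero quadratic differential on the sphere has at least four poles, counted with multiplicity. So $\psi_j$ is weakly conformal, and
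$$\psi_j^*\Eucl=\tfrac12|d\psi_j|^2\hyp\to\tfrac18\hyp.$$
For large $j$, it is therefore a conformal harmonic immersion, hence minimal.
\end{proof}

\section{Triangle groups with cusps}\label{sec3}

Let $\Gamma\subset\PSL_2(\mathbb R)$ be a triangle group with at least one cusp, and set $O:=\Gamma\backslash\mathbb H^2$. Let $\Gamma_j$ be a residual sequence, $G_j:=\Gamma/\Gamma_j$ and $N_j:=|G_j|$. There are finitely many conjugacy classes of torsion elements, so $\Gamma_j$ is torsion-free for large $j$. Let $S_j:=\Gamma_j\backslash\mathbb H^2$, and let $\bar S_j$ be the closed Riemann surface obtained by filling the punctures.

\begin{thm}\label{cusped}
For large $j$, there are weakly conformal harmonic maps $\psi_j$ from $\bar S_j$ to Euclidean unit spheres, equivariant for orthogonal representations of $G_j$, with the following properties. The lifts of $\psi_j^*\Eucl$ converge to $\frac18\hyp$ smoothly on compact subsets of $\mathbb H^2$, and
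$$\lim_{j\to\infty}\frac1{N_j}\Area(\bar S_j,\psi_j^*\Eucl)=\frac18\Area(O,\hyp).$$
\end{thm}

\subsection{Preliminaries}
Let $\sigma$ be a finite positive measure on a closed Riemann surface $\Sigma$. Let $\ind(\sigma)$ be the largest dimension of a space of smooth real functions on which
$$q_\sigma(f):=\int|df|^2-\int f^2d\sigma$$
is negative definite. The index is lower semicontinuous under weak convergence of measures. If $\sigma$ has bounded density, one may use $H^1$ functions in its definition. We use three known results.

\begin{itemize}
\item[(A)] \cite{Kor93,GNY04} There is $c(\Sigma)>0$ such that $\ind(\sigma)\ge c(\Sigma)\,\sigma(\Sigma)-1$ for all $\sigma$ with bounded density.
\item[(B)] \cite{Kok14} If $\sigma$ has bounded density, $\dim\ker q_\sigma$ is bounded in terms of $\ind(\sigma)$ and the genus of $\Sigma$.
\item[(C)] \cite{SU81} A harmonic map of finite energy from a punctured disk to a sphere extends smoothly over the puncture. There is $\epsilon_0>0$ such that a harmonic map $\psi$ from the unit disk to a unit sphere with $\int|d\psi|^2\le\epsilon_0$ is bounded in every $C^r$ on the disk of radius $\frac12$. The constants do not depend on the dimension of the sphere \cite[Subsection 1.2]{Son24}.
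\end{itemize}

\begin{lem}\label{few}
There are $\epsilon_j\downarrow0$ and $k_j=o(N_j)$ such that $S_j$ has fewer than $k_j$ Laplace eigenvalues in $[0,\frac14-\epsilon_j]$.
\end{lem}

\begin{proof}
Fix $\epsilon>0$. Choose smooth functions on $O$ with $\chi_1^2+\chi_2^2=1$ and $|d\chi_1|^2+|d\chi_2|^2\le\epsilon/2$, where $\chi_1$ has compact support and $\chi_2$ is supported in the cusps. Functions supported in the cusps of $S_j$ have Rayleigh quotient at least $\frac14$. So an eigenfunction $f$ of $L^2$-norm $1$ with eigenvalue at most $\frac14-\epsilon$ satisfies
$$\tfrac14-\tfrac\epsilon2\ge\int|d(\chi_1f)|^2+\int|d(\chi_2f)|^2\ge\tfrac14\int\chi_2^2f^2.$$
Hence $\int\chi_1^2f^2\ge2\epsilon$. The number of such eigenvalues is thus at most $\frac1{2\epsilon}\tr\big(\chi_1\,1_{[0,1/4-\epsilon]}(\Delta)\,\chi_1\big)$.

Inserting the weight $\chi_1^2$ in \eqref{heat} shows that the measures $B\mapsto\frac1{N_j}\tr(\chi_11_B(\Delta)\chi_1)$ converge vaguely to a measure supported in $[\frac14,\infty)$. So this number is $o(N_j)$. Now let $\epsilon\to0$ slowly.
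\end{proof}

The next lemma is a local substitute for Proposition \ref{const}. We write $\mathbb D_r$ for the Euclidean disk of radius $r$.

\begin{lem}\label{obstacle}
There is a universal $\epsilon_*\in(0,\epsilon_0]$ with the following property. Let $T\ge16$, and let $u:\mathbb D_1\to\mathbb R^m$ satisfy $|u|\le1$ and $\Delta u=Wu$. Suppose that $0\le W\le2T$, and that $W\ge T$ a.e. on $\{|u|<1\}$. If $\int_{\mathbb D_1}(W+|du|^2)\le\epsilon_*$, then $|u|=1$ on $\mathbb D_{1/2}$.
\end{lem}

\begin{proof}
Rescale the disk of radius $2T^{-1/2}$ about a point of $\mathbb D_{1/2}$ to $\mathbb D_2$. The integrals are scale invariant, so the hypotheses hold on $\mathbb D_2$ with $T=1$. We must show that $|u(0)|=1$.

We have $\|\Delta u\|_{L^4}\le C\epsilon_*^{1/4}$, and hence $|du|\le C\epsilon_*^{1/4}$ on $\mathbb D_1$. The set $\Omega:=\{|u|<1\}\cap\mathbb D_1$ has area at most $\epsilon_*$, so it is not all of $\mathbb D_1$. Therefore $1-|u|^2\le C\epsilon_*^{1/4}$ on $\mathbb D_1$.

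If $\epsilon_*$ is small, then $\Delta|u|^2=2W|u|^2-2|du|^2\ge1$ on $\Omega$. So $1-|u|^2-|z|^2/4$ is subharmonic on $\Omega$. It is nonpositive on $\partial\Omega$, hence on $\Omega$. This excludes $0\in\Omega$.
\end{proof}

\subsection{Construction of the maps}
\begin{prop}\label{exist}
For each large $j$ there are an equivariant harmonic map $\psi_j$ from $\bar S_j$ to a Euclidean unit sphere, and a $G_j$-invariant measure $\sigma_j$, such that:
\begin{enumerate}
\item $\sigma_j$ is a weak limit of measures with bounded density and index less than $k_j$;
\item $\sigma_j(\bar S_j)\ge(\frac14-2\epsilon_j)N_j\Area(O)$;
\item $\sigma_j$ is the sum of $|d\psi_j|^2dv$ and finitely many atoms, each of mass at least $\epsilon_*/3$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $j$ and a smooth $G_j$-invariant area form $dA$ on $\bar S_j$. For large $T$, let $\mathcal W_T$ be the set of invariant measures $\sigma$ with $0\le\sigma\le T\,dA$. By weak compactness, some $\sigma^T\in\mathcal W_T$ has maximal total mass subject to $\ind(\sigma^T)<k_j$. By (A), its mass is bounded independently of $T$.

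Restrict the measure $(\frac14-\epsilon_j)\,dv_{\hyp}$ to a large invariant compact subset of $S_j$. The essential spectrum of $S_j$ starts at $\frac14$, so by Lemma \ref{few} this restriction has index less than $k_j$. It lies in $\mathcal W_T$ for large $T$. Hence $\sigma^T$ satisfies the lower bound in (2).

\textbf{The first order condition.} Let $E:=\ker q_{\sigma^T}$. Suppose that some $\sigma\in\mathcal W_T$ had larger mass than $\sigma^T$, and that $f\mapsto-\int f^2d(\sigma-\sigma^T)$ were positive definite on $E$. Then moving slightly towards $\sigma$ would increase the mass without increasing the index. This is impossible.

By separation of convex sets, there are a number $c\ge0$ and a nonnegative tensor $A=\sum_if_i\otimes f_i$ on $E$, not both zero, such that $u^T:=(f_i)$ satisfies
$$\int(c-|u^T|^2)\,d(\sigma-\sigma^T)\le0\qquad\text{for all }\sigma\in\mathcal W_T.$$
After averaging $A$ over $G_j$, the function $\langle u^T(x),u^T(y)\rangle$ is $G_j$-invariant. Then
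\begin{equation}\label{bang2}
\sigma^T=T\,dA\ \text{ on }\{|u^T|^2<c\},\qquad\sigma^T=0\ \text{ on }\{|u^T|^2>c\}.
\end{equation}
The function $|u^T|^2$ is subharmonic on the second set. So this set is either empty or all of $\bar S_j$, and it is empty since $\sigma^T\ne0$. In particular $c>0$, as otherwise $A=0$ too. We normalize $c=1$, so that $|u^T|\le1$. By (B), we may assume that the number of components of $u^T$ does not depend on $T$.

\textbf{The limit $T\to\infty$.} Since the components of $u^T$ lie in $E$ and $|u^T|\le1$, every Lipschitz function $\varphi$ satisfies
$$\int\varphi^2|du^T|^2\le2\int\varphi^2d\sigma^T+4\int|d\varphi|^2.$$
Along a subsequence, $\sigma^T$ converges weakly to a measure $\sigma_j$, and $|du^T|^2dv$ to a measure $\tau$. Logarithmic cutoff functions give $\tau(\{x\})\le2\sigma_j(\{x\})$ for all $x$.

Let $Z$ be the finite set of points $x$ with $\sigma_j(\{x\})\ge\epsilon_*/3$. Around any other point, \eqref{bang2} and Lemma \ref{obstacle} apply in a small conformal disk, for large $T$. So near that point $|u^T|=1$. There $u^T$ is a smooth harmonic map and $\sigma^T=|du^T|^2dv$.

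By (C), a subsequence of $u^T$ converges smoothly outside $Z$, and the limit extends to a harmonic map $\psi_j$ on $\bar S_j$. Properties (1)--(3) follow. The function $\langle\psi_j(x),\psi_j(y)\rangle$ is invariant, so $\psi_j$ is equivariant for an orthogonal representation on the span of its image.
\end{proof}

\subsection{No mass escapes into the cusps}
Write each cusp of $O$ as $\{\operatorname{Im}z>Y_0\}/\mathbb Z$, with these regions disjoint. For $Y\ge2Y_0$, let $B_j(Y)\subset\bar S_j$ be the union of the punctures and the preimages of the regions $\{\operatorname{Im}z>Y\}$.

\begin{lem}\label{tight}
There is $C>0$ such that $\limsup_j\frac1{N_j}\sigma_j(B_j(Y))\le C/Y$ for all $Y\ge2Y_0$.
\end{lem}

\begin{proof}
Fix a cusp of $O$. Over it lie $N_j/w_j$ cusps of $S_j$, all of width $w_j$. Since the sequence is residual, $w_j\to\infty$. Let
$$B=\{\operatorname{Im}z>Y\}/w_j\mathbb Z\ \cup\ \{\infty\}$$
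be one of the corresponding disks, and let $\sigma$ have bounded density.

Identify $B$ conformally with a hemisphere, and apply (A) on the sphere to $\frac13\sigma|_B$. We obtain a space of functions on $B$, of dimension at least $c\,\sigma(B)-1$, whose nonzero elements satisfy $3\int_B|df|^2<\int_Bf^2d\sigma$. Here $c>0$ is universal.

Require in addition that the Fourier coefficients of $f|_{\partial B}$ of order $|m|\le w_j/Y$ vanish. This imposes at most $2w_j/Y+1$ conditions. Extend $f$ harmonically to the collar $\{Y/2<\operatorname{Im}z<Y\}$, with value $0$ on $\{\operatorname{Im}z=Y/2\}$, and then by $0$. The energy of the $m$-th mode in the collar is $\coth(\pi|m|Y/w_j)\le2$ times the energy of its harmonic extension to $B$. So the extended function has energy at most $3\int_B|df|^2$, and $q_\sigma$ is negative on it.

Different disks give functions with disjoint supports. Summing over the disks,
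$$\ind(\sigma)\ge c\sum_B\sigma(B)-\frac{2N_j}{Y}-\frac{2N_j}{w_j}.$$
Apply this to the measures in Proposition \ref{exist} (1). The disks are open, so the resulting bound on their mass passes to $\sigma_j$. We conclude using $k_j=o(N_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusped}]
The Hopf differential of $\psi_j$ is holomorphic on $\bar S_j$ and $G_j$-invariant. The map $\bar S_j\to\bar S_j/G_j$ has at most three branch values on a sphere. So $\psi_j$ is weakly conformal, as in the proof of Theorem \ref{main}.

Let $\tilde\sigma_j$ be the lift of $\sigma_j|_{S_j}$ to $\mathbb H^2$, and fix $f\in C_c^\infty(\mathbb H^2)$. For large $j$, the support of $f$ embeds in $S_j$. Each of its $N_j$ translates meets a bounded number of the others, so a definite proportion of them are pairwise disjoint. Since $\ind(\sigma_j)=o(N_j)$, we must have
$$\int f^2d\tilde\sigma_j\le\int|df|^2\qquad\text{for large }j.$$
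So the measures $\tilde\sigma_j$ are locally bounded, and any subsequential limit $\sigma$ satisfies the same inequality.

By Lemma \ref{tight}, the mass of $\sigma$ on $O$ is finite, and is the limit of $\sigma_j(\bar S_j)/N_j$ along the subsequence. By Proposition \ref{exist} (2), it is at least $\frac14\Area(O)$. On the other hand, Lemma \ref{test} gives
$$\int_O\varphi^2d\sigma\le\int_O\big(|d\varphi|^2+\tfrac14\varphi^2\big)dv.$$
So equality holds at $\varphi=1$, and the first variation yields $\sigma=\frac14dv$. Hence, along the whole sequence,
\begin{equation}\label{mass}
\tilde\sigma_j\to\tfrac14dv,\qquad\sigma_j(\bar S_j)/N_j\to\tfrac14\Area(O).
\end{equation}

Fix a compact subset of $\mathbb H^2$. For large $j$, all disks of a small fixed radius centered in it have $\tilde\sigma_j$-mass less than $\epsilon_*/3$. By Proposition \ref{exist} (3), $\tilde\sigma_j=|d\psi_j|^2dv$ on these disks. By (C) and \eqref{mass}, $|d\psi_j|^2\to\frac14$ smoothly on compact sets. So $\psi_j^*\Eucl=\frac12|d\psi_j|^2\hyp$ converges as claimed.

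This convergence gives the lower bound for the area. The upper bound follows from \eqref{mass}, because the area is at most $\frac12\sigma_j(\bar S_j)$.
\end{proof}

\section{Applications}\label{sec4}

\subsection{Surfaces with many automorphisms}
\begin{proof}[Proof of Theorem \ref{app1}]
Suppose that the first claim fails for a sequence $\Sigma_j=\Gamma_j\backslash\mathbb H^2$ whose systoles tend to infinity. The subgroups $\Gamma_j$ form a residual sequence in the triangle group $\Gamma$. Apply Theorem \ref{main} (3) to the regular representations of $\Gamma/\Gamma_j$. The maps descend to $\Sigma_j$, and their pullback metrics converge smoothly to $\frac18\hyp$, which has curvature $-8$. This is a contradiction.

The Macbeath curves are uniformized by principal congruence subgroups of the $(2,3,7)$ group, of level a prime ideal above $\ell$ \cite{Dza07}. So each $\gamma\ne e$ has nontrivial image in $\PSL_2(\mathbb F_\ell)$ for large $\ell$. By the character table of this group, a nontrivial irreducible character has degree at least $(\ell-1)/2$, and has modulus at most $\sqrt\ell$ at nontrivial elements. Thus every sequence of such representations with $\ell\to\infty$ converges in distribution. The same argument by contradiction proves the second claim.
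\end{proof}

\subsection{Modular curves}
\begin{proof}[Proof of Theorem \ref{app2}]
The principal congruence subgroups form a residual sequence in the triangle group $\PSL_2(\mathbb Z)$. Let $\psi_\ell$ be given by Theorem \ref{cusped}, and keep the notation of Section \ref{sec3} with $j=\ell$.

By that theorem, the part of $X(\ell)$ lying over a large compact subset of $O$ carries an arbitrarily large proportion of the $h_\ell$-area, as $\ell\to\infty$. Balls of any fixed radius centered in this part lift injectively to $\mathbb H^2$ for large $\ell$. On them, $h_\ell$ converges smoothly to $\frac18\hyp$. This proves Benjamini--Schramm convergence.

The Gauss equation gives $K_{h_\ell}\le1$. Together with the previous paragraph, this shows that
$$\int(K_{h_\ell}+8)_+\,dv_{h_\ell}=o(N_\ell).$$
Let $b_\ell\ge0$ be the total branching order of $\psi_\ell$. By the Gauss--Bonnet formula,
$$\int K_{h_\ell}\,dv_{h_\ell}=2\pi\big(\chi(\bar S_\ell)+b_\ell\big)\ge2\pi\chi(S_\ell)=-N_\ell\Area(O).$$
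The area of $h_\ell$ is $(\frac18+o(1))N_\ell\Area(O)$, so $\int(K_{h_\ell}+8)\,dv_{h_\ell}\ge-o(N_\ell)$. Since $|s|=2s_+-s$, we conclude that $\int|K_{h_\ell}+8|\,dv_{h_\ell}=o(N_\ell)$.
\end{proof}

\subsection{Locally symmetric spaces}
\begin{proof}[Proof of Theorem \ref{app3}]
The groups $\pi_1(M_j)$ form a residual sequence in $\pi_1(M)$. Apply Theorem \ref{main} (2) to the regular representations of the deck groups. The maps descend to $M_j$, and their pullback metrics descend to $M$. These converge to $\frac{\lambda_0}ng_X$, so the maps are immersions for large $j$.
\end{proof}

\end{document}
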